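# Semiprimeness of crossed products over semisimple weak Hopf algebras: a solution of the Cohen–Fischman problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a semisimple weak Hopf algebra of dimension $n$ over an arbitrary field. We prove that every crossed product of a semiprime algebra by $H$ with invertible cocycle is semiprime. For Hopf algebras this answers a question posed by Cohen and Fischman in 1986. The main step is a Bergman–Isaacs theorem with a sharp bound: if $R$ is an $H$-module algebra without unit and $(R^H)^m=0$, then $R^{mn}=0$. The same method gives a Clifford theorem for every finite-dimensional Hopf algebra $H$: a simple $A\#H$-module has length at most $\dim H$ over $A$. We also show that the Jacobson radical of any algebra is stable under any action of a finite-dimensional cosemisimple Hopf algebra.

## 1. Introduction

Throughout, $k$ is an arbitrary field, and all Hopf algebras and weak Hopf algebras are finite-dimensional over $k$. Other algebras are associative and of arbitrary dimension. They are unital unless we say otherwise.

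### The problem

Alonso Álvarez, Fernández Vilaboa and González Rodríguez [AFG] construct the crossed products $A\times_\sigma H$ of an algebra by a cocommutative weak Hopf algebra. For commutative $A$ they classify these by a Sweedler cohomology group. Cocommutativity has since been removed from the construction [GGV1]. The basic structural question about these algebras is whether Maschke's theorem holds for them:

> If $H$ is semisimple and $A$ is semiprime, is $A\times_\sigma H$ semiprime?

The question has been open even for ordinary Hopf algebras and trivial $\sigma$, where it is due to Cohen and Fischman [CF]; see also [Mo, Question 4.4.7]. Lomp's survey [Lo] proposes weak Hopf algebras as a place to look for a counterexample.

### Previous results

The known positive answers restrict either $H$ or $A$.

* **Restrictions on $H$.** The answer is positive for group algebras (Fisher–Montgomery [FM]) and their duals (Cohen–Montgomery [CM]). In characteristic zero it is positive for semisolvable Hopf algebras and their twists (Montgomery–Schneider [MS]; see [Lo]).
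* **Restrictions on $A$.** The answer is positive for right noetherian $A$ (Skryabin–Van Oystaeyen [SV]) and for PI algebras in characteristic zero (Linchenko–Montgomery [LM]). Borges and Lomp [BoL] extended the PI result to involutive weak Hopf algebras.

Two companion problems have been open as well.

The first asks whether nilpotent invariants force an algebra to be nilpotent. This holds for finite groups of invertible order (Bergman–Isaacs [BI]) and for finite group gradings (Cohen–Rowen [CR]). For general semisimple Hopf algebras it was known under finiteness hypotheses, such as the existence of suitable artinian quotient rings; see Skryabin's survey [Sk2]. Bahturin and Linchenko [BL] proved that the following are equivalent for a Hopf algebra $H$, and that they force $H$ to be semisimple:

* every $H$-module algebra without unit whose invariants are nilpotent is nilpotent;
* every $H$-module algebra whose invariants satisfy a polynomial identity satisfies a polynomial identity.

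The second asks whether the Jacobson radical $J(A)$ is stable under a cosemisimple Hopf action. Positive results were known for finite-dimensional algebras and certain PI algebras; see [LMS], and [Ch] for recent work on the finite-dimensional case.

### Results

We solve all three problems, with no finiteness assumption on the algebra and no assumption on the characteristic. An ideal of a comodule algebra is *costable* if it is a subcomodule.

**Theorem A.** *Let $H$ be a semisimple weak Hopf algebra of dimension $n$.*

1. *Let $B$ be a right $H$-comodule algebra. Every ideal $I$ with $I^m=0$ lies in a costable ideal $I'$ with $(I')^{mn}=0$. The prime radical of $B$ is costable.*
2. *A weak crossed product $A\times_\sigma H$ with invertible cocycle is semiprime if and only if $A$ has no nonzero nilpotent $H$-stable ideal. In particular, it is semiprime whenever $A$ is.*

Part 2 includes all smash products, and all ordinary crossed products $A\#_\sigma H$ with invertible cocycle.

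**Theorem B.** *Let $H$ be a semisimple weak Hopf algebra of dimension $n$, and let $R$ be an $H$-module algebra, not necessarily unital. If $(R^H)^m=0$, then $R^{mn}=0$.*

The exponent is best possible in terms of $m$ and $n$. To see this, grade $xk[x]/(x^{mn})$ by the degree modulo $n$. For a group $G$ with $R^G=0$, Bergman and Isaacs obtained the exponent $|G|$ when $G$ is solvable, and a much larger exponent in general.

Theorem B and the Bahturin–Linchenko theorem give the following at once.

**Corollary.** *A Hopf algebra $H$ is semisimple if and only if every $H$-module algebra whose invariants satisfy a polynomial identity itself satisfies one.*

Our last theorem concerns ordinary Hopf algebras. Its first part needs no semisimplicity.

**Theorem C.** *Let $H$ be a Hopf algebra of dimension $n$.*

1. *If $A$ is an $H$-module algebra, every simple left $A\#H$-module has length at most $n$ over $A$. Hence $J(A)^n\subseteq J(A\#H)$.*
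2. *If moreover $H$ is cosemisimple, every simple left $A\#H$-module is semisimple over $A$, and $J(A)$ is $H$-stable.*
3. *If $H$ is semisimple, $A\#_\sigma H$ is a crossed product with invertible cocycle, and $J(A)$ contains no nonzero $H$-stable ideal, then $J(A\#_\sigma H)=0$.*

### The method

For a grading by a finite group, Theorem B is the pigeonhole principle applied to the degrees of the partial products of a word. In general there are no degrees to follow. We replace them by probability distributions on subobjects.

Section 2 shows that such a distribution can be pushed through a multiplication map without losing mass, in a way that is compatible with tensoring by every object. The construction uses a Harder–Narasimhan filtration, as in the stability theory of quiver representations. The extremal argument in Lemma 2.1 is close in spirit to Skryabin's use of maximal ranks in [Sk1]. Theorem B then follows by an argument modelled on Poincaré recurrence, and it implies Theorem A.

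Theorem C uses the same construction, together with a lemma of Amitsur and the projectivity theorem of Skryabin and Van Oystaeyen.

## 2. A transport lemma

In this section $(\mathcal C,d)$ is one of the following:

* a fusion category over an algebraically closed field, with $d$ the Frobenius–Perron dimension [EGNO];
* the category of finite-dimensional modules over a Hopf algebra, with $d=\dim_k$.

We use only the following properties. The category is abelian and rigid monoidal, so $\otimes$ is exact. Objects have finite length, and there are finitely many simple objects up to isomorphism. The function $d$ is additive on exact sequences, multiplicative on tensor products, and positive on nonzero objects. In particular, $d$ takes finitely many values on the subobjects of a fixed object. We suppress associativity constraints.

Fix a morphism $Y\otimes F\to G$. For an object $X$ and a subobject $U\subseteq F\otimes X$, write $YU\subseteq G\otimes X$ for the image of
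$$Y\otimes U\longrightarrow Y\otimes F\otimes X\longrightarrow G\otimes X.$$
Then $Y(U\otimes Z)=(YU)\otimes Z$ for every object $Z$.

Given $g:X\to X''$, put $U'=U\cap\ker(1_F\otimes g)$ and $U''=(1_F\otimes g)(U)$. The morphism $1_G\otimes g$ maps $YU$ onto $YU''$ and kills $YU'$. Therefore
$$d(U)=d(U')+d(U''),\qquad d(YU)\ge d(YU')+d(YU''). \tag{1}$$

**Lemma 2.1.** *If $d(YU)\ge\lambda\, d(U)$ for all $U\subseteq F$, then $d(YU)\ge\lambda\, d(U)$ for all $X$ and all $U\subseteq F\otimes X$.*

*Proof.* We may assume $F\neq0$. Let $\kappa$ be the minimum of $d(YU)/d(U)$ over all simple $X$ and all nonzero $U\subseteq F\otimes X$. It exists because only finitely many ratios occur. Applying (1) to quotient maps and using induction on the length of $X$, we get
$$d(YU)\ge\kappa\, d(U)\quad\text{for all } X \text{ and all } U\subseteq F\otimes X. \tag{2}$$
It remains to show that $\kappa\ge\lambda$.

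Choose $U\subseteq F\otimes X$ attaining $\kappa$. Let $X^\vee$ be the dual of $X$ with evaluation $g:X\otimes X^\vee\to\mathbf 1$. Put
$$W=U\otimes X^\vee\subseteq F\otimes(X\otimes X^\vee).$$
Then $d(YW)=\kappa\, d(W)$. The restriction of $1_F\otimes g$ to $W$ corresponds to the inclusion of $U$ under the adjunction
$$\operatorname{Hom}(U\otimes X^\vee,F)\cong\operatorname{Hom}(U,F\otimes X).$$
Its image $W''\subseteq F$ is therefore nonzero. Let $W'$ be its kernel. By (1), (2) and the hypothesis,
$$\kappa\, d(W')+\kappa\, d(W'')=d(YW)\ge\kappa\, d(W')+\lambda\, d(W'').$$
Hence $\kappa\ge\lambda$. ∎

Call $Y\otimes F\to G$ *nondegenerate* if $YU\ne0$ for every nonzero $U\subseteq F$.

**Lemma 2.2 (transport).** *Let $Y\otimes F\to G$ be nondegenerate, with $F\ne0$. There are subobjects $G_1\subseteq\dots\subseteq G_s=YF$ and real numbers $c_1,\dots,c_s\ge0$ such that*
$$\sum_j c_j\,d(G_j)=d(F),\qquad c_s\ge \frac1{d(Y)},$$
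*and, for every $X$ and every $U\subseteq F\otimes X$,*
$$d(U)\le\sum_j c_j\; d\bigl(YU\cap(G_j\otimes X)\bigr).$$

*Proof.* Put $F_0=0$. While $F_{j-1}\ne F$, choose $F_j$ with $F_{j-1}\subsetneq F_j\subseteq F$ so as to minimize
$$\lambda_j=\frac{d(YF_j)-d(YF_{j-1})}{d(F_j)-d(F_{j-1})}.$$
The process ends with $F_s=F$. Put $G_j=YF_j$.

We have $\lambda_1>0$ by nondegeneracy. We have $\lambda_j\le\lambda_{j+1}$, since otherwise $F_{j+1}$ would have given a smaller ratio at step $j$. The induced morphisms
$$Y\otimes(F_j/F_{j-1})\longrightarrow G_j/G_{j-1} \tag{3}$$
are epimorphisms, so $\lambda_s\le d(Y)$. By minimality, (3) satisfies the hypothesis of Lemma 2.1 with $\lambda=\lambda_j$.

Put $c_j=\lambda_j^{-1}-\lambda_{j+1}^{-1}$ for $j<s$, and $c_s=\lambda_s^{-1}$. Summation by parts gives
$$\sum_jc_j\,d(G_j)=\sum_j\frac{d(G_j)-d(G_{j-1})}{\lambda_j}=d(F).$$

Now let $U\subseteq F\otimes X$. Let $U_j$ be the image of $U\cap(F_j\otimes X)$ in $(F_j/F_{j-1})\otimes X$, and put $w_j=d(YU\cap(G_j\otimes X))$. The image of $YU\cap(G_j\otimes X)$ in $(G_j/G_{j-1})\otimes X$ has dimension $w_j-w_{j-1}$. It contains $YU_j$, formed using (3). Lemma 2.1 thus gives $w_j-w_{j-1}\ge\lambda_j\,d(U_j)$. Therefore
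$$d(U)=\sum_jd(U_j)\le\sum_j\frac{w_j-w_{j-1}}{\lambda_j}=\sum_jc_jw_j.\qquad∎$$

### States

Let $M$ be an object of $\mathcal C$, or a directed union of such objects. A *state* on $M$ is a finite formal sum $\mu=\sum_Fc_F[F]$, where the $F$ are nonzero subobjects of $M$ of finite length, $c_F\ge0$, and $\sum_F c_F\,d(F)=1$. For $X\in\mathcal C$ and $U\subseteq M\otimes X$, put
$$\mu(U)=\sum_Fc_F\;d\bigl(U\cap(F\otimes X)\bigr).$$
This function is increasing in $U$. For $U,U'\subseteq M\otimes X$ it satisfies
$$0\le\mu(U)\le d(X),\qquad \mu(U+U')\ge\mu(U)+\mu(U')-\mu(U\cap U'). \tag{4}$$
The last inequality holds because $(U+U')\cap Z\supseteq(U\cap Z)+(U'\cap Z)$ for each $Z=F\otimes X$.

## 3. Nilpotent invariants

### Fusion categories

Let $\mathcal C$ be a fusion category over an algebraically closed field of any characteristic. Put $D=\sum_Xd(X)^2$, where $X$ runs over the isomorphism classes of simple objects.

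An ind-object of $\mathcal C$ is an arbitrary direct sum of simple objects. For an ind-object $M$, let $M^{\rm inv}$ be the sum of the images of all morphisms $\mathbf 1\to M$. The functor $M\mapsto M^{\rm inv}$ is exact.

For $F\in\mathcal C$ and simple $X$, the number $d((F\otimes X)^{\rm inv})$ is the multiplicity of $X^\vee$ in $F$. Since $d(X^\vee)=d(X)$, we get $\sum_Xd(X)\,d((F\otimes X)^{\rm inv})=d(F)$. Hence every state $\mu$ on $M$ satisfies
$$\sum_{X\text{ simple}}d(X)\;\mu\bigl((M\otimes X)^{\rm inv}\bigr)=1. \tag{5}$$

**Theorem 3.1.** *Let $R$ be an ind-object of $\mathcal C$ with an associative multiplication, and suppose $(R^{\rm inv})^m=0$. If $R^N\neq0$, then $N+1\le mD$.*

*Proof.* **Step 1: a sequence of states.** Choose $Y\subseteq R$ of finite length with $Y^N\ne0$. Here powers denote products inside $R$. Adjoin a unit to $R$ and put $Y^0=\mathbf 1$.

For $0\le i\le N$, let $K_i$ be the largest subobject of $Y^i$ with $Y^{N-i}K_i=0$, and put $M_i=Y^i/K_i$. Then $M_0=\mathbf 1$. Since $Y^jK_i\subseteq K_{i+j}$, multiplication induces morphisms
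$$Y^j\otimes M_i\to M_{i+j}\qquad(i+j\le N),$$
which are compatible with the products $Y^j\otimes Y^{j'}\to Y^{j+j'}$. If $U\subseteq Y^i$ and $YU\subseteq K_{i+1}$, then $U\subseteq K_i$. So each $Y\otimes M_i\to M_{i+1}$ is nondegenerate.

Put $\mu_0=[\mathbf 1]$. Given a state $\mu_i$ on $M_i$ with $i<N$, replace each term $[F]$ by the sum $\sum_jc_j[G_j]$ that Lemma 2.2 provides for $Y\otimes F\to M_{i+1}$. The result is a state $\mu_{i+1}$ on $M_{i+1}$. Applying the inequality of that lemma to each $U\cap(F\otimes X)$ gives
$$\mu_{i+1}(YU)\ge\mu_i(U)\quad\text{for all }X\text{ and all }U\subseteq M_i\otimes X. \tag{6}$$
The states $\mu_i$ do not depend on $X$.

**Step 2: counting returns to the invariants.** Fix a simple object $X$. For $j\geq1$ put $Z_j=(Y^j)^{\rm inv}\subseteq R^{\rm inv}$. If $E\subseteq(M_i\otimes X)^{\rm inv}$, then $E$ is a sum of copies of $\mathbf 1$, so $(Y^j\otimes E)^{\rm inv}=Z_j\otimes E$. By exactness,
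$$(Y^jE)^{\rm inv}=Z_jE. \tag{7}$$

Define subobjects $E_i^r\subseteq(M_i\otimes X)^{\rm inv}$ by
$$E_i^0=(M_i\otimes X)^{\rm inv},\qquad E_i^{r+1}=\sum_{0\le l<i}Z_{i-l}\,E_l^r.$$
Any product of $m$ of the $Z_j$ vanishes. Hence $E_i^m=0$ for all $i$.

Fix $r$ and put $W_i=\sum_{0\le l\le i}Y^{i-l}E_l^r\subseteq M_i\otimes X$. For $i\ge1$ we have $W_i=YW_{i-1}+E_i^r$. By (7),
$$YW_{i-1}\cap E_i^r\subseteq(YW_{i-1})^{\rm inv}=E_i^{r+1}.$$
Thus (4) and (6) give
$$\mu_i(W_i)\ge\mu_{i-1}(W_{i-1})+\mu_i(E_i^r)-\mu_i(E_i^{r+1}).$$
Also $W_0=E_0^r$ and $E_0^{r+1}=0$. Summing over $i$, we obtain
$$d(X)\ge\mu_N(W_N)\ge\sum_{i=0}^N\bigl(\mu_i(E_i^r)-\mu_i(E_i^{r+1})\bigr).$$
Summing over $r=0,\dots,m-1$ gives
$$m\,d(X)\ge\sum_{i=0}^N\mu_i\bigl((M_i\otimes X)^{\rm inv}\bigr).$$

**Step 3: averaging.** Multiply the last inequality by $d(X)$ and sum over the simple objects $X$. By (5), the result is $mD\ge N+1$. ∎

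### Weak Hopf algebras

We write $\Delta(h)=h_1\otimes h_2$ and $\varepsilon_t(h)=h_1S(h_2)$. We use these standard facts [BNS, NV, ENO].

* The subalgebra $H_t=\varepsilon_t(H)$ is separable, and $\Delta(zh)=zh_1\otimes h_2$ for $z\in H_t$. If $H$ is semisimple, then $H$ is separable.
* Left $H$-modules form a monoidal category, with product $\Delta(1)(U\otimes_kV)$ and unit $\mathbf 1=H_t$. Evaluation at $1$ identifies $\operatorname{Hom}_H(\mathbf 1,V)$ with
$$V^H=\{v\in V: h\cdot v=\varepsilon_t(h)\cdot v\text{ for all }h\in H\}.$$
* If $k$ is algebraically closed and $H$ is semisimple, the finite-dimensional modules form a multifusion category $\mathcal C$. Write $\mathbf 1=\bigoplus_a\mathbf 1_a$ with $\mathbf 1_a$ simple. Then $\mathcal C$ is the direct sum of the categories $\mathcal C_{ab}=\mathbf 1_a\otimes\mathcal C\otimes\mathbf 1_b$. These multiply like matrix units, and each $\mathcal C_{aa}$ is a fusion category.

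An $H$-module algebra without unit is an $H$-module $R$ with an associative product such that $h\cdot(xy)=(h_1\cdot x)(h_2\cdot y)$. Taking $h=1$ shows that the product factors through $\Delta(1)(R\otimes_kR)$. So $R$ is an algebra in the monoidal category, and categorical products of submodules are their ordinary products. For a unital module algebra one also requires $h\cdot1=\varepsilon_t(h)\cdot1$.

**Proof of Theorem B.** Since $H$ is separable and invariants commute with field extension, we may assume that $k$ is algebraically closed.

Let $R^{\rm inv}$ be the sum of the images of all morphisms $\mathbf 1\to R$. The product of $m$ such morphisms $f_1,\dots,f_m$ is the morphism $\mathbf 1\cong\mathbf 1^{\otimes m}\to R$ corresponding to $f_1(1)\cdots f_m(1)\in(R^H)^m=0$. Hence $(R^{\rm inv})^m=0$.

Write $R=\bigoplus R_{ab}$, where $R_{ab}=\mathbf 1_a\otimes R\otimes\mathbf 1_b$. Then $R_{aa}$ is an algebra among the ind-objects of $\mathcal C_{aa}$, and its invariant part lies in $R^{\rm inv}$.

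Choose a constant $C$ with $d(X)\le C\dim_kX$ for all $X\in\mathcal C_{aa}$. Applying this to tensor powers gives $d(X)^j\le C(\dim_kX)^j$ for all $j$, so $d(X)\le\dim_kX$. Put
$$n_a=\sum_{X\in\mathcal C_{aa}\text{ simple}}(\dim_kX)^2.$$
Then $\sum_an_a\le n$, and Theorem 3.1 gives $R_{aa}^{\,mn_a}=0$.

Finally, $R^{mn}$ is the sum of the products $R_{a_0a_1}R_{a_1a_2}\cdots R_{a_{mn-1}a_{mn}}$. Among the $mn+1$ indices $a_0,\dots,a_{mn}$, some $a$ occurs more than $mn_a$ times. The product then has a factor contained in $R_{aa}^{\,mn_a}$, so it is zero. ∎

## 4. Proof of Theorem A

### Part 1

Put $K=H^*$. A right $H$-comodule algebra $B$ is a left $K$-module algebra, and its costable ideals are its $K$-stable ideals. Form the smash product $B\#K=B\otimes_{K_t}K$, where $z\in K_t$ acts on $B$ from the right by $b\mapsto b(z\cdot1)$, and
$$(a\#f)(b\#g)=a(f_1\cdot b)\#f_2g.$$
It contains $B=B\#1$. It is an $H$-module algebra under $h\cdot(b\#f)=b\#f_1\langle f_2,h\rangle$; see [Ni, NV].

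Let $I$ be an ideal of $B$ with $I^m=0$. Since $K_t$ is semisimple, $R=I\otimes_{K_t}K$ embeds in $B\#K$. It is an $H$-stable right ideal.

The action of $H$ on $K$ is left $K_t$-linear, and its invariants are $K_t$. As $I$ is flat over $K_t$, it follows that
$$R^H=I\otimes_{K_t}K_t=I.$$
Theorem B gives $R^{mn}=0$. The two-sided ideal $L=(B\#K)R$ therefore satisfies $L^{mn}=0$.

For $f\in K$ and $b\in B$ we have
$$(1\#f_1)(b\#1)(1\#S(f_2))=(f_1\cdot b)\#\varepsilon_t(f_2)=(f_1\cdot b)(f_2\cdot1)\#1=(f\cdot b)\#1. \tag{8}$$
Thus $I'=L\cap B$ is a $K$-stable ideal containing $I$, and $(I')^{mn}=0$.

Now let $P$ be the sum of all costable ideals contained in the prime radical of $B$. Then $B/P$ has no nonzero nilpotent costable ideal. By what we have just proved, $B/P$ is semiprime. Hence $P$ is the prime radical. ∎

### Part 2

Let $B=A\times_\sigma H$ be a weak crossed product as in [AFG] or, for general $H$, [GGV1, GGV2]. Thus $A$ is a weak left $H$-module algebra, and $\sigma$ is an invertible normal cocycle satisfying the twisted module condition. The underlying space of $B$ is the image of the idempotent $a\otimes h\mapsto a(h_1\cdot1)\otimes h_2$ on $A\otimes H$.

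Put $\gamma(h)=(h_1\cdot1)\otimes h_2$. We need only the following known properties.

* $B$ is a right $H$-comodule algebra containing $A$. It is spanned by the elements $a\gamma(h)$, and its coaction is $a\gamma(h)\mapsto a\gamma(h_1)\otimes h_2$.
* $\gamma(h)a=(h_1\cdot a)\gamma(h_2)$ for $a\in A$ and $h\in H$.
* There is a linear map $\bar\gamma:H\to B$ with $\gamma(h_1)\bar\gamma(h_2)=\gamma(\varepsilon_t(h))=h\cdot1\in A$.

The last property is where invertibility of $\sigma$ enters. See [GGV1] and [GGV2, Proposition 1.39], or [Mo, Chapter 7] for ordinary Hopf algebras.

Write the coaction as $b\mapsto b_0\otimes b_1$, and put $q(b)=b_0\bar\gamma(b_1)$. Then $q(a\gamma(h))=a(h\cdot1)$. It follows that $q(B)\subseteq A$ and $b=q(b_0)\gamma(b_1)$ for all $b\in B$. Moreover,
$$\gamma(h_1)\,a\,\bar\gamma(h_2)=(h_1\cdot a)(h_2\cdot1)=h\cdot a.$$
If $L$ is a costable ideal of $B$, then $q(L)\subseteq L\cap A$. Consequently
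$$L=(L\cap A)B,\quad\text{and}\quad L\cap A\text{ is an }H\text{-stable ideal of }A. \tag{9}$$

Suppose $B$ is not semiprime. Part 1 gives a nonzero nilpotent costable ideal $L$. By (9), $L\cap A$ is a nonzero nilpotent $H$-stable ideal of $A$.

Conversely, let $I$ be a nonzero nilpotent $H$-stable ideal of $A$. Then $BI\subseteq IB$, so $IB$ is a nonzero nilpotent ideal of $B$. ∎

## 5. Simple modules and the Jacobson radical

In this section $H$ is any Hopf algebra of dimension $n$, $A$ is an $H$-module algebra, and $\Lambda=A\#H$. We use Section 2 with $d=\dim_k$.

### A preorder on simple modules

Let $V$ be a left $\Lambda$-module and $X$ an $H$-module. Then $V\otimes X$ is a $\Lambda$-module, with $A$ acting on the first factor and $H$ acting diagonally.

The antipode is bijective. Hence $\Lambda$ is free of rank $n$ as a right $A$-module, and $\Lambda\otimes_AV\cong V\otimes H$ via $h\otimes v\mapsto h_1v\otimes h_2$.

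Let $H^*$ be the dual of the regular module, with $(hf)(x)=f(S(h)x)$, and put $\widetilde V=V\otimes H^*$. As an $A$-module, $\widetilde V\cong V^n$. There are isomorphisms, natural in the $\Lambda$-module $L$,
$$\operatorname{Hom}_\Lambda(L,\widetilde V)\cong\operatorname{Hom}_\Lambda(L\otimes H,V)\cong\operatorname{Hom}_A(L,V). \tag{10}$$

For simple $\Lambda$-modules $L$ and $V$, write $L\preceq V$ if these spaces are nonzero. This holds if and only if $L$ embeds in $\widetilde V$, and if and only if $V$ is a quotient of $L\otimes H$. It is also equivalent to $L$ embedding, as an $A$-module, in a finite direct sum of copies of $V$. So $\preceq$ is reflexive and transitive.

### Finiteness of socles

The following lemma is due to Amitsur [Am]. We include a proof.

**Lemma 5.1.** *Let $\dim_kF<\infty$, and let $\Phi\subseteq\operatorname{Hom}_k(F,W)$ be a subspace. If $\{\varphi(v):\varphi\in\Phi\}$ is infinite-dimensional for every nonzero $v\in F$, then $\Phi$ contains an injective map.*

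*Proof.* We use induction on $\dim F$, the case $\dim F\le1$ being clear. Choose $\varphi\in\Phi$ that is injective on some hyperplane. We may assume that $\ker\varphi$ is a line.

Choose a hyperplane $F'\supseteq\ker\varphi$. By induction, some $\psi\in\Phi$ induces an injection $F'\to W/\varphi(F)$. The space $L=\psi^{-1}(\varphi(F))$ then has dimension at most $1$, and $L\cap\ker\varphi=0$. It contains both $\ker\psi$ and $\ker(\psi+\varphi)$. If both kernels were nonzero, both would equal $L$, giving $0\neq L\subseteq\ker\varphi$. So $\psi$ or $\psi+\varphi$ is injective. ∎

Put $\delta=1/(n^3+1)$. A state on a $\Lambda$-module means a state on its underlying $H$-module. If $V$ is simple, the division algebra $\Gamma=\operatorname{End}_\Lambda(V)$ acts on $\widetilde V$ through the first factor, by $\Lambda$-endomorphisms.

**Lemma 5.2.** *Let $V$ be simple. Let $P\subseteq\Sigma\subseteq\widetilde V$ be $\Lambda$-submodules such that $\Sigma$ is $\Gamma$-stable and $\dim_k\Sigma/P=\infty$. For every state $\mu$ on $V$ there is a state $\mu'$ on $V$ with*
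$$\mu'(\Sigma)\ge\mu(P)+\delta.$$

*Proof.* By taking convex combinations, we may assume $\mu=[F]/\dim F$.

A nonzero vector of $V$ can be sent to any element of $\Sigma$ by a $\Gamma$-linear map $V\to\Sigma$. By Lemma 5.1, there is therefore a $\Gamma$-linear map $\varphi:V\to\Sigma$ that induces an injection $F\to\Sigma/P$.

Choose bases $(h_l)$ of $H$ and $(\xi_i)$ of $H^*$, and write $\varphi(v)=\sum_i\varphi_i(v)\otimes\xi_i$. Each $\varphi_i:V\to V$ is $\Gamma$-linear. By the Jacobson density theorem, $\varphi_i$ agrees on $F$ with an element $\sum_la_{il}\#h_l$ of $\Lambda$. Put
$$Y=k1+\sum_{i,l}H\cdot a_{il}\subseteq A.$$
This is an $H$-submodule of dimension at most $n^3+1$. Since $F$ is $H$-stable, $\varphi(F)\subseteq YF\otimes H^*$. Hence
$$\dim\bigl(\Sigma\cap(YF\otimes H^*)\bigr)-\dim\bigl(P\cap(YF\otimes H^*)\bigr)\ge\dim F. \tag{11}$$

The $H$-linear map $Y\otimes F\to YF$ is nondegenerate because $1\in Y$. Take $G_j$ and $c_j$ from Lemma 2.2, and put
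$$\mu'=\frac1{\dim F}\sum_jc_j[G_j].$$
Since $YP\subseteq P$, that lemma gives $\mu'(P)\ge\mu(P)$. Every $G_j$ contributes a nonnegative amount to $\mu'(\Sigma)-\mu'(P)$. By (11), the term $G_s=YF$ contributes at least $c_s\ge\delta$. ∎

**Proposition 5.3.** *Let $V$ be a simple $\Lambda$-module.*

1. *The socle of the $\Lambda$-module $\widetilde V$ has finite length.*
2. *If $\dim_kV=\infty$, there are at most $n/\delta$ isomorphism classes of simple modules $L\preceq V$.*

*Proof.* By (4), the values of a state on submodules of $\widetilde V$ lie in $[0,n]$.

(1) The socle $\Sigma$ is $\Gamma$-stable. Suppose it has infinite length. Given a state $\mu=\sum c_F[F]$, let $P$ be the submodule generated by the finitely many spaces $\Sigma\cap(F\otimes H^*)$. Then $\mu(P)=\mu(\Sigma)$. Also $P$ has finite length, so $\dim_k\Sigma/P=\infty$. Lemma 5.2 gives a state with $\mu'(\Sigma)\ge\mu(\Sigma)+\delta$. Iterating contradicts the bound $n$.

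(2) Let $L_1,\dots,L_t\preceq V$ be pairwise nonisomorphic. Each $L_i$ is infinite-dimensional, since $V$ is a quotient of $L_i\otimes H$. Let $\Sigma_i$ be the sum of the isotypic components of types $L_1,\dots,L_i$ in the socle of $\widetilde V$, with $\Sigma_0=0$. These submodules are $\Gamma$-stable, and each $\Sigma_i/\Sigma_{i-1}$ is infinite-dimensional. Starting from any state $\mu_0$, Lemma 5.2 gives states with $\mu_i(\Sigma_i)\ge\mu_{i-1}(\Sigma_{i-1})+\delta$. Hence $t\delta\le n$. ∎

Call a simple module $T$ *terminal* if $T\preceq T'$ implies $T'\preceq T$.

**Corollary 5.4.** *For every simple $V$ there is a terminal $T$ with $V\preceq T$.*

*Proof.* If $V$ is finite-dimensional, then $V\otimes H$ has finitely many simple quotients up to isomorphism. Choose one that is maximal for $\preceq$.

If $V$ is infinite-dimensional, so is every $T\succeq V$. By Proposition 5.3(2), we can choose such a $T$ with the greatest number of isomorphism classes of predecessors. If $T\preceq T'$, then $T$ and $T'$ have the same predecessors, so $T'\preceq T$. ∎

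### Terminal modules

We use the following theorem of Skryabin and Van Oystaeyen [Sk1, SV], in the form stated in [Sk2, Corollary 2.6].

> **Projectivity theorem.** Let $E$ be a semiprimary $H$-module algebra with no nonzero nilpotent $H$-stable ideal. Let $M$ be a right $E$-module and a left $H$-module such that $h(vf)=(h_1v)(h_2\cdot f)$ for all $h\in H$, $v\in M$, $f\in E$. Then $M$ is a projective $E$-module.

**Proposition 5.5.** *Let $T$ be terminal. Then $T$ has length at most $n$ over $A$, and every $A$-submodule of $T$ is a sum of images of $A$-endomorphisms of $T$. If $H$ is cosemisimple, $T$ is a semisimple $A$-module.*

*Proof.* **Step 1: every nonzero $A$-module quotient $Q$ of a finite direct sum $T^r$ has a nonzero $A$-linear map to $T$.**

For nonzero $v\in T$ we have $T=A(Hv)$, so $T$ is finitely generated over $A$. Thus $\Lambda\otimes_AQ$ is a nonzero finitely generated $\Lambda$-module, and it has a simple quotient $T'$. Then $\operatorname{Hom}_A(Q,T')\ne0$, and so $T\preceq T'$. As $T$ is terminal, $T'$ embeds in $T^n$ over $A$. This proves the claim.

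**Step 2: $T$ is projective over $E=\operatorname{End}_A(T)$.**

Write endomorphisms on the right. The standard formula
$$v(h\cdot f)=h_2\bigl((S^{-1}(h_1)v)f\bigr)$$
makes $E$ an $H$-module algebra, and $h(vf)=(h_1v)(h_2\cdot f)$.

If $I$ is a nonzero $H$-stable ideal of $E$, then $TI$ is a nonzero $\Lambda$-submodule. So $TI=T$, and $I$ is not nilpotent.

By (10), $E\cong\operatorname{Hom}_\Lambda(T,\widetilde T)$ as a left vector space over $\Gamma=\operatorname{End}_\Lambda(T)\subseteq E$. Its dimension $\ell$ is the multiplicity of $T$ in the socle of $\widetilde T$. This is finite by Proposition 5.3(1). Hence $E$ is left artinian, and in particular semiprimary. The projectivity theorem now shows that $T$ is a projective right $E$-module.

**Step 3: the $A$-submodules of $T$.**

A projective module over a semiprimary ring $E$ is a direct sum of modules $eE$ with $e$ idempotent [AF, §27]. So we can write $T=\bigoplus_\alpha v_\alpha E$. Here $v_\alpha=v_\alpha e_\alpha$ for an idempotent $e_\alpha$, and $f\mapsto v_\alpha f$ is injective on $e_\alpha E$.

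For finitely many distinct indices, labelled $1,\dots,r$, we claim that
$$A\cdot(v_1,\dots,v_r)=Te_1\oplus\dots\oplus Te_r. \tag{12}$$
Otherwise Step 1 gives a nonzero $A$-linear map $\bigoplus_i Te_i\to T$ that kills $(v_1,\dots,v_r)$. Such a map has the form $(t_i)\mapsto\sum_it_if_i$ with $f_i\in e_iE$. But $\sum_iv_if_i=0$ forces every $f_i$ to vanish. This proves (12).

Any $x\in T$ can be written as a finite sum $x=\sum_iv_if_i$ with $f_i\in e_iE$. By (12), $Ax=\sum_iTf_i$. Hence every $A$-submodule $N\subseteq T$ satisfies
$$N=T\,I(N),\qquad\text{where } I(N)=\{f\in E:Tf\subseteq N\}. \tag{13}$$
In particular, $N$ is a sum of images of endomorphisms.

Each $I(N)$ is a left ideal of $E$. By (13), the map $N\mapsto I(N)$ preserves strict inclusions. So $T$ has length at most $\ell$ over $A$. Finally, $T^\ell$ embeds in $\widetilde T\cong T^n$, and comparing lengths over $A$ gives $\ell\le n$.

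**Step 4: the cosemisimple case.**

Suppose $H^*$ is semisimple. The algebra $E$ is an $H^*$-comodule algebra with no nonzero nilpotent costable ideal. By Theorem A(1) it is semiprime, and so it is semisimple artinian. Each $I(N)$ then equals $Ee$ for an idempotent $e$. By (13), $N=Te$ is a direct summand of $T$. Thus $T$ is semisimple over $A$. ∎

### Proof of Theorem C

We first show that every simple $\Lambda$-module $V$ is terminal. Choose a terminal $T\succeq V$. Then $V$ embeds in $T^n$ over $A$. By Proposition 5.5, $V$ has finite length over $A$, so it contains a simple $A$-submodule $N$. This $N$ embeds in $T$. By the same proposition, $N$ is an $A$-module quotient of $T$. Hence $T\preceq V$, and $V$ is terminal too.

Proposition 5.5 now gives the assertions about simple modules in parts 1 and 2. In particular, $J(A)^n$ annihilates every simple $\Lambda$-module. This completes part 1.

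For the radicals we use an elementary observation. Suppose that $A$ is a subalgebra of $B$ and a direct summand of $B$ as a left $A$-module. Then
$$J(B)\cap A\subseteq J(A). \tag{14}$$
Indeed, for $a$ in the ideal $J(B)\cap A$, we can project an equation $(1-a)b=1$ onto $A$. This shows that $1-a$ is right invertible in $A$. The observation applies to smash products and to crossed products.

Suppose $H$ is cosemisimple. Every simple $\Lambda$-module is semisimple over $A$, so $J(A)\subseteq J(\Lambda)$. By (14), $J(A)=J(\Lambda)\cap A$. This ideal is $H$-stable, because $h\cdot a=h_1aS(h_2)$ in $\Lambda$. This proves part 2.

Finally, suppose $H$ is semisimple, and let $B=A\#_\sigma H$ be as in part 3. The cosemisimple Hopf algebra $H^*$ acts on $B$. By part 2, $J(B)$ is costable. By (9) and (14), $J(B)\cap A$ is an $H$-stable ideal contained in $J(A)$, so it is zero. Then (9) gives $J(B)=0$. ∎

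**Remark.** Suppose $A$ itself is a simple left $A\#H$-module. Taking $T=A$ above gives $E=A$ and $\Gamma=A^H$. So $A$ has left dimension at most $\dim H$ over the division ring $A^H$. In particular, the hypothesis of finite Goldie rank in the theorem of Bergen, Cohen and Fischman on irreducible actions [BCF] holds automatically.
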